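\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\wW}{\widehat{W}}
\newcommand{\veps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remarks}[section]

\title{On Reeb orbits and fillings of contact connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Weinstein conjecture for all non-trivial contact connected sums: if neither summand is a homotopy sphere, then every Reeb flow on the sum has a contractible closed orbit. Above dimension three, this was known under assumptions on the fundamental group or on the torsion in homology. We also show that the cohomology ring and the Symplectic Cohomology of a Weinstein filling of a connected sum split like those of a boundary connected sum, if the first Chern class vanishes on spheres. Both results come from an explicit Hamiltonian which reverses the handle attachment in Floer theory, although the filling need not contain a handle.
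\end{abstract}

\section{Introduction}
\subsection{Main results}
All contact manifolds in this paper are closed, connected, cooriented and of dimension $2n-1\geq5$. The Weinstein conjecture, \cite{Wei79}, predicts a closed orbit for every Reeb flow on such a manifold. A contact manifold is \emph{hypertight} if one of its Reeb flows has no contractible closed orbit, multiple covers included.

The contact connected sum $Y=Y_1\#Y_2$ is obtained by attaching a symplectic 1-handle to $Y_1\sqcup Y_2$, see \cite{Wei91}. The belt sphere of the handle divides $Y$ into the punctured summands $Y_1^\circ$ and $Y_2^\circ$. The sum is called \emph{non-trivial} if neither summand is a homotopy sphere.

In dimension three, Hofer, \cite{Hof}, showed that non-trivial sums are never hypertight. Geiges and Zehmisch, \cite{GZ}, extended this to higher dimensions in two cases: when both summands have non-trivial fundamental group, and when $Y$ is simply connected with torsion-free homology. We settle the general case.

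\begin{theorem}\label{thmW}
Let $Y_1$ and $Y_2$ be contact manifolds of the same dimension, neither of which is a homotopy sphere. Then every Reeb flow on $Y_1\#Y_2$ has a contractible closed orbit.
\end{theorem}

\begin{remark}~
\begin{itemize}
\item No fillability, non-degeneracy or condition on Chern classes is assumed.
\item Some exception for spheres is necessary. The unit cotangent bundle of $T^n$ is hypertight, and it is its own connected sum with the standard sphere. We do not decide which other contact spheres can be summands of a hypertight manifold.
\item The arguments of \cite{Hof}, \cite{GZ} and \cite{GNW} fill the belt sphere with holomorphic discs and then show that such a filling is topologically impossible. However, Ruberman, \cite{Rub}, observed that the belt sphere of a non-trivial sum of rational homology spheres can be null-homotopic. Our proof uses the pair-of-pants product to handle this situation.
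\end{itemize}
\end{remark}

Our second result concerns fillings. In dimension three, Eliashberg, \cite{Eli}, proved that every filling of $Y_1\#Y_2$ arises from a filling of $Y_1\sqcup Y_2$ by attaching a 1-handle. The higher dimensional analogue is open (see the introduction of \cite{BGMZ}). Ghiggini, Niederkr\"uger and Wendl, \cite{GNW}, showed that the belt sphere is null-bordant in every symplectically aspherical filling, and null-homotopic if $\dim Y=5$.

We prove a version of Eliashberg's theorem for cohomology rings. Coefficients lie in $\K$, which is $\Z$ or a field. We write $SH^\ast(W)$ for the unital ring obtained as a direct limit of Floer groups of contractible orbits. In the homological notation of \cite{Fau}, $SH^j$ is $SH_{n-j}$, and $SH^+_\ast$ is the positive part.

\begin{theorem}\label{thmF}
Let $W$ be a Liouville filling of $Y=Y_1\#Y_2$ whose first Chern class vanishes on spheres. Then at least one of the following holds.
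\begin{itemize}
\item[(a)] There is a class $c\neq0$ in $H^1(W)$ which vanishes in $H^1(Y)$ and in $SH^1(W)$ and satisfies $c\cup H^{>0}(W)=0$.
\item[(b)] There are splittings into graded ideals
\[H^{>0}(W)=A_1\oplus A_2,\qquad SH^\ast(W)=B_1\oplus B_2,\]
such that the canonical map sends $A_i$ to $B_i$, while $A_1$ restricts to zero on $Y_2^\circ$ and $A_2$ restricts to zero on $Y_1^\circ$.
\end{itemize}
If $W$ is a Weinstein domain, then (b) holds.
\end{theorem}

These are the two patterns produced by an actual 1-handle whose cocore is non-separating or separating, respectively.

Following Fauck, \cite{Fau}, a contact structure is \emph{asymptotically finitely generated (a.f.g.)} in degree $k$ with bound $b_k$ if it has a cofinal sequence of contact forms and period bounds, each providing at most $b_k$ generators of degree $k$. By \cite{Fau}, Prop.~1.5, the rank of $SH^+_k(W;\Z_2)$ is then at most $b_k$ for every filling $W$ as above with $\pi_1(Y)\to\pi_1(W)$ injective.

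\begin{corollary}\label{cor}
Let $W$ be as in Thm.~\ref{thmF}, and let $\K$ be a field over which neither summand is a homology sphere. Then $SH_k^+(W)\neq0$ for some $k\leq n$. In particular, if $\K=\Z_2$ and $\pi_1(Y)\to\pi_1(W)$ is injective, then $Y$ cannot be a.f.g.\ with bound $0$ in all degrees $k\leq n$.
\end{corollary}

Our starting point is the idea behind this rank bound. One works with Hamiltonians that are linear with respect to different contact boundaries, and one chooses them so that a handle contributes few generators, of known degrees. Whatever follows from this count holds for all fillings at once. The handle Hamiltonians of Cieliebak, \cite{Cie}, and Fauck have a critical point at the centre of the handle, whose index is moved by a fast rotation.

An arbitrary filling contains no such centre. We therefore shift the critical point off the core of the handle and into the symplectization of $Y$. This yields a Hamiltonian on any manifold $\wW$ of one of the following two types:
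\begin{itemize}
\item[(I)] $\wW$ is the completion of a Liouville filling $W$ of $Y$;
\item[(II)] $Y$ is hypertight and $\wW$ is its symplectization.
\end{itemize}
Its Floer cohomology is described by the next two propositions.

\begin{proposition}\label{propA}
Let $Y=Y_1\#Y_2$ and let $\wW$ be of type (I) or (II). For $\ell=1,2,3$ there are $\Z_2$-graded $\K$-modules $F_\ell$, associative and graded commutative products $F_\ell\otimes F_{\ell'}\to F_{\ell+\ell'}$ for $\ell+\ell'\leq3$, and graded maps
\[H^\ast(\wW)\overset{\iota}{\longrightarrow}F_\ell\overset{\res}{\longrightarrow}H^\ast(Y_1^\circ)\times H^\ast(Y_2^\circ)\]
with the following properties. Here $k_i(u)\in\K$ denotes the component of $\res(u)$ in $H^0(Y_i^\circ)$.
\begin{enumerate}
\item Both maps respect products, and $\res\circ\,\iota$ is the usual restriction.
\item There is an exact triangle
\[H^\ast(\wW)\overset{\iota}{\longrightarrow}F_\ell\overset{p}{\longrightarrow}D_\ell\longrightarrow H^{\ast+1}(\wW)\]
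with $D_\ell^{ev}=\K$ and $D_\ell^{odd}=\K$. For even $u$ we have $p(u)=k_2(u)-k_1(u)$.
\item If $c_1(\wW)$ vanishes on spheres, then everything is $\Z$-graded. The generator of $D_\ell^{ev}$ has degree $0$, and that of $D_\ell^{odd}$ has degree at most $3-2n$.
\item The maps $\iota$ and $\res$ and the triangle exist for every local coefficient system $\mathcal L$ on $\wW$ and are natural in $\mathcal L$. In this case $D_\ell^{ev}$ is a fibre of $\mathcal L$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{propB}
There are graded modules $S_\ell$ with products as above and graded maps $\sigma:F_\ell\to S_\ell$ respecting products, such that:
\begin{itemize}
\item for type (I), $S_\ell=SH^\ast(W)$ and $\sigma\circ\iota$ is the canonical map;
\item for type (II), $\sigma\circ\iota$ is an isomorphism. As an additive statement, this holds naturally for all local coefficient systems.
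\end{itemize}
\end{proposition}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmW}}}]
Assume that $Y$ is hypertight and take $\wW$ of type (II). Let $K_\ell\subset F_\ell$ be the kernel of $\sigma$. By Prop.~\ref{propB}, $\iota$ is injective and $F_\ell=\operatorname{im}\iota\oplus K_\ell$. Hence $p$ maps $K_\ell$ isomorphically onto $D_\ell$, so that
\begin{equation}\label{eqK}
k_2-k_1:K_\ell^{ev}\longrightarrow\K\quad\text{is an isomorphism.}
\end{equation}
As $\sigma$ respects products, we also have $K_1\cdot F_1\subset K_2$.

\underline{Step 1: Choice of a summand.} Let $\K=\Z$, let $\kappa$ generate $K_1^{ev}$ and put $d_i=k_i(\kappa)$. Then $d_2-d_1=\pm1$. Both $\kappa\cdot\iota(1)$ and $\kappa\cdot\kappa$ lie in $K_2^{ev}$, which has rank one. Their images $(d_1,d_2)$ and $(d_1^2,d_2^2)$ under $(k_1,k_2)$ are therefore linearly dependent. This means
\[d_1d_2(d_2-d_1)=0.\]
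After renumbering the summands and changing the sign of $\kappa$ if necessary, we have $d_1=0$ and $d_2=1$. We claim that $Y_2$ is a homotopy sphere.

\underline{Step 2: Homology.} Let $\K$ be a field, and keep the name $\kappa$ for the image of $\kappa$ under the change of coefficients. Take $a\in H^j(Y)$ with $j>0$ even. The product $\kappa\cdot\iota(a)$ lies in $K_2^{ev}$, and both $k_i$ vanish on it. By (\ref{eqK}) it is zero, and so
\[\res(\kappa)|_{Y_2^\circ}\cup a|_{Y_2^\circ}=0.\]
The first factor is $1$ plus terms of positive degree, hence invertible. Thus $a|_{Y_2^\circ}=0$.

For $0<j<2n-1$, the restriction $H^j(Y)\to H^j(Y_2^\circ)\cong H^j(Y_2)$ is onto. So $Y_2$ has no cohomology in positive even degrees. Its dimension is odd, and Poincar\'e duality shows that it is a $\K$-homology sphere. As the field was arbitrary, $Y_2$ is an integral homology sphere.

\underline{Step 3: Fundamental group.} The group $\Gamma=\pi_1(Y_2^\circ)=\pi_1(Y_2)$ is a free factor of $\pi=\pi_1(Y)$. Let $\mathcal L$ be the local system with fibre $\Z[\pi]$. The augmentation $\Z[\pi]\to\Z$ is onto, and $p:K_1^{ev}\to D_1^{ev}$ is an isomorphism for both coefficient systems. So $\kappa$ lifts to a class with coefficients in $\mathcal L$. It follows that $d_2=1$ is the augmentation of an element of
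\[H^0(Y_2^\circ;\mathcal L)=\Z[\pi]^\Gamma.\]
If $\Gamma$ is infinite, this group is zero. If $\Gamma$ is finite, all its elements have augmentation divisible by $|\Gamma|$. Hence $\Gamma$ is trivial, and $Y_2$ is a homotopy sphere.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmF}}}]
By Prop.~\ref{propA}, the map $\iota:H^j(W)\to F_\ell^j$ is an isomorphism for $j\geq2$, and there is an exact sequence
\begin{equation}\label{eqS}
0\to H^0(W)\to F_\ell^0\overset{k_2-k_1}{\longrightarrow}\K\to H^1(W)\to F_\ell^1\to0.
\end{equation}
Let $c\in H^1(W)$ be the image of $1\in\K$ for $\ell=1$. Since $\iota(c)=0$, the class $c$ vanishes in $SH^1(W)$ and on both $Y_i^\circ$, hence on $Y$. For $a\in H^{>0}(W)$ we get $\iota(c\cup a)=\iota(c)\cdot\iota(a)=0$ in degrees $\geq2$, and so $c\cup a=0$. Thus (a) holds if $c\neq0$. This cannot happen for Weinstein domains, where $H^1(W,Y)\cong H_{2n-1}(W)=0$.

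Now let $c=0$. Multiplication by $\iota(1)\in F_1$ defines maps $\nu:F_\ell\to F_{\ell+1}$ which commute with $\iota$, $\res$ and $\sigma$. Hence $k_2-k_1$ is onto in (\ref{eqS}) for all $\ell$. It follows that
\[(k_1,k_2):F_\ell^0\to\K\times\K\qquad\text{and}\qquad\iota:H^{>0}(W)\to F_\ell^{>0}\]
are isomorphisms. In particular, $\nu$ is an isomorphism in all degrees $\geq0$.

The formula $u\ast v=\nu^{-1}(u\cdot v)$ makes $R=F_1^{\geq0}$ a graded commutative ring with unit $\iota(1)$, for which $\iota$, $\res$ and $\sigma$ are ring homomorphisms. Let $e_1,e_2\in R^0\cong\K\times\K$ be the idempotents $(1,0)$ and $(0,1)$. Then $A_i=\iota^{-1}(e_i\ast R^{>0})$ and $B_i=\sigma(e_i)\cdot SH^\ast(W)$ satisfy (b).
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Corollary \ref{cor}}}]
Suppose that $SH_k^+(W)=0$ for all $k\leq n$. Then $H^j(W)\to SH^j(W)$ is onto for $j=0$ and injective for $j>0$. This excludes (a). In (b), one of the $B_i$ must vanish, say $B_2$, because $\dim SH^0(W)\leq1$. Hence $A_2=0$, and all of $H^{>0}(W)$ restricts to zero on $Y_2^\circ$.

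By Lefschetz duality, the image $I$ of $H^\ast(W)$ in $H^\ast(Y)$ is its own annihilator under the Poincar\'e pairing. Take $a\in H^j(Y_2)$ with $0<j<2n-1$ and pull it back along the collapse map $Y\to Y_2$. The pullback annihilates $I$, so it lies in $I$ and vanishes on $Y_2^\circ$. Thus $a=0$, and $Y_2$ is a $\K$-homology sphere, a contradiction. The last claim follows from Fauck's rank bound.
\end{proof}

\subsection{Structure of the paper}
Section \ref{secFloer} sets up Floer cohomology on both types of manifolds. Everything there is standard once solutions are confined to compact sets, and we prove the confinement in the form we need. For related arguments at the positive end see \cite{Fau}, \cite{MU} and \cite{Gro}. Floer theory in symplectizations was developed in \cite{AFM} and \cite{CO}.

Section \ref{secNeck} constructs the Hamiltonian, determines its closed orbits and proves the two propositions. The map $\res$ is an action truncation, as is Viterbo's transfer map in \cite{Vit}. Idempotents were used to study boundary connected sums by McLean, \cite{McL}.

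\section{Floer cohomology}\label{secFloer}
\subsection{Setup}
Let $\lambda$ be the Liouville form of $\wW$, let $\omega=d\lambda$ and let $Z$ be the Liouville vector field, with flow $\varphi_Z$. The symplectization $SY$ is an open subset of $\wW$. A function $h$ on $SY$ is \emph{homogeneous} if $Z\cdot h=h$. Positive homogeneous functions $h$ correspond to contact forms on $Y$, via $\lambda|_{\{h=1\}}$.

For type (II), fix a contact form $\alpha$ without contractible closed Reeb orbits. Let $R_\alpha$ be its Reeb field and $r_\alpha$ its homogeneous function.

We use the conventions
\[\omega(\cdot,X_G)=dG,\qquad \mathcal A^G(\gamma)=\int\gamma^\ast\lambda-\int G(\gamma)\,dt,\qquad \partial_su+J(\partial_tu-X_G)=0.\]
Inputs lie at $s=+\infty$ and outputs at $s=-\infty$. Only contractible orbits are used as generators. A Hamiltonian $G$ is \emph{admissible} if
\begin{itemize}
\item near the positive end, it is a positive homogeneous function plus a constant and has no 1-periodic orbits;
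\item near the negative end, if there is one, it equals $const-b\,r_\alpha$ with $b>0$;
\item all its contractible 1-periodic orbits are non-degenerate.
\end{itemize}
As in \cite{Fau}, the contact form at the positive end may depend on $G$.

All operations below count solutions of $(du-X_P)^{0,1}=0$ on genus zero surfaces with one output, where $P$ is a 1-form with values in functions on $\wW$. Each surface consists of cylinders (ends or necks) and of a remaining part which varies in a compact family. On the cylinders, $P=G\,dt$ with $G$ admissible.

We take $J$ and $X_P$ to be $Z$-invariant on the ends of $\wW$. At the positive end, $J$ is of contact type and the Hamiltonian term is monotone, so that the asymptotic orbits bound the energy in the usual way. At the negative end, $J$ is a fixed cylindrical structure for $\alpha$, and $X_P=-R_\alpha\otimes\beta$ for a 1-form $\beta$. No monotonicity is needed there, since $r_\alpha$ is bounded.

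\subsection{A No-Escape Lemma for both ends}
\begin{lemma}\label{lemEsc}
For Floer data as above and any $E$, all solutions with contractible asymptotic orbits and energy at most $E$ lie in a fixed compact subset of $\wW$.
\end{lemma}

\begin{proof}
On each end write $u=(a,v)\in\R\times Y$ with $Z=\partial_a$. After scaling $\alpha$, we may assume that the negative end is $\{a\leq0\}$ with $a=\log r_\alpha$. For type (I), ignore all statements about this end.

\underline{Step 1: Hofer energy.} On the negative end, the equation says that the $\ker\alpha$-component of $dv$ is complex linear and that
\begin{equation}\label{eqCR}
v^\ast\alpha+\beta=-da\circ j.
\end{equation}
In particular $v^\ast d\alpha\geq0$. The energy density there is $d\big(e^a(v^\ast\alpha+\beta)\big)-e^ad\beta$. The set $\{a\leq0\}$ is compact, and we may assume that its boundary is regular. Stokes' theorem gives
\[\int_{\{a\leq0\}}v^\ast d\alpha=\int_{\{a=0\}}v^\ast\alpha\leq E+2\int|d\beta|=:E'.\]
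For each regular value $a_0\leq0$, the integral of $v^\ast\alpha+\beta$ over $\{a=a_0\}$ is then at most $E'+\int|d\beta|$. So the Hofer energy on the negative end is uniformly bounded.

\underline{Step 2: Gradient bound.} We claim that $|du|\leq C$ uniformly, in a metric which is $Z$-invariant on the ends. Otherwise, rescaling yields a non-constant holomorphic plane.

If the base points of the rescaling tend to the positive end, this plane has symplectic area at most $\lim e^{-a}E=0$, which is impossible. In the remaining cases, it is a plane of finite Hofer energy, either in the symplectization of $(Y,\alpha)$ or in $\wW$, and in the latter case it has finite area. Exactness prevents it from extending to a sphere. By \cite{Hof} (see also \cite{BEHWZ}), it then produces a contractible closed orbit of $R_\alpha$, a contradiction.

\underline{Step 3: Positive end.} Let $G$ be the Hamiltonian on one of the cylinders. On the positive end, $X_G$ is $Z$-invariant and has no 1-periodic orbit. By the Arzel\`a--Ascoli theorem, $\int|\dot\gamma-X_G|^2dt$ has a positive lower bound on loops $\gamma$ far out in this end. So the set of $s$ for which $u(s,\cdot)$ is such a loop has bounded measure. Together with Step 2, this bounds $a$ from above.

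\underline{Step 4: Negative end.} Consider a cylinder on which $\beta=b\,dt$, and let $\bar a(s)$ be the mean value of $a(s,\cdot)$. By (\ref{eqCR}),
\[\bar a'(s)=b+\int_{S^1}v(s,\cdot)^\ast\alpha.\]
We claim that there is an $\hbar>0$ with the following property: if $[s-1,s+1]\times S^1$ is mapped to the negative end and has $\int v^\ast d\alpha<\hbar$, then $\bar a'(s)>0$.

If not, Step 2 and elliptic regularity give a limit with $v^\ast d\alpha=0$ and $\int v(s,\cdot)^\ast\alpha\leq-b$. This limit takes values in a single Reeb trajectory, and $v(s,\cdot)$ winds around it a non-zero number of times. But $v(s,\cdot)$ is contractible, because the surface has genus zero and all asymptotic orbits are contractible. This contradicts the choice of $\alpha$.

By Step 1, the pieces with $\int v^\ast d\alpha\geq\hbar$ occur for a set of $s$ of measure at most $2E'/\hbar$. Now start anywhere on the surface and move to the output, passing every cylinder in the direction of decreasing $s$. While we are deep in the negative end, $\bar a$ can grow only on this exceptional set and within distance 1 of the non-cylindrical part. By Step 2, its total growth is bounded. The output orbit lies outside the negative end, so $a$ is bounded from below.
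\end{proof}

\subsection{Continuation maps, products and action filtration}\label{secFacts}
With Lem.~\ref{lemEsc}, the usual constructions apply on both types of manifolds. We refer to \cite{Rit} for products and orientations. We list the facts that we need.
\begin{itemize}
\item[(F1)] Each admissible $G$ has a complex $FC(G)$ with cohomology $FH(G)$. It is $\Z_2$-graded, and $\Z$-graded if $c_1$ vanishes on spheres. The differential lowers the action. If the homogeneous part of $G$ is at most that of $G'$, there is a continuation map $FH(G)\to FH(G')$, and these maps are functorial. If $G\leq G'$ everywhere, continuation does not raise the action. Local systems on $\wW$ may be used as coefficients, by transport along $u(\cdot,0)$.

\item[(F2)] If the multiples involved are admissible, there are products
\[FH(\ell G)\otimes FH(\ell'G)\to FH\big((\ell+\ell')G\big),\]
defined by a small perturbation of $P=G\otimes\beta$ with $\beta$ closed. They are associative, graded commutative and compatible with continuation. Up to an arbitrarily small error, the action of the output is at most the sum of the actions of the inputs. If $G\leq G'$ everywhere, the homotopies expressing this compatibility obey the same estimate.

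\item[(F3)] Call an admissible Morse function $G$ \emph{small} if, for all $0<\tau\leq1$, every 1-periodic orbit of $\tau G$ is constant and non-degenerate. Then $FH(G)\cong H^\ast(\wW)$. If $c$ is a regular value and $\{G\leq c\}$ is compact, the quotient complex generated by the critical points in this set computes $H^\ast(\{G\leq c\})$. These identifications take the quotient maps to restrictions and the products to cup products. They commute with continuation between small functions.

\item[(F4)] For type (I), $SH^\ast(W)$ is the direct limit of the groups $FH(G)$, with the product induced by (F2).
\end{itemize}
Fact (F3) is the comparison of Floer and Morse theory, cf.\ \cite{SZ} and \cite{Rit}. It is proved by letting $\tau\to0$, where solutions converge to gradient lines and trees. Followed backwards from the output, these descend along $G$. They therefore stay away from the negative end, towards which $G$ increases.

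The action of a constant orbit $x$ is $-G(x)$. Such an orbit has a \emph{local degree} $n-\mu_{CZ}(x)\in\Z$, computed in the constant trivialization. For small $G$, it is the Morse index.

\begin{lemma}\label{lemTri}
Let $G\leq G'$ be admissible and autonomous. Assume that they have the same contractible 1-periodic orbits, that these are constant, and that $G=G'$ on them. Then the continuation map has the form
\[x\longmapsto n_x\,x+(\text{critical points with larger value}).\]
If $G=G'$ near $x$, then $n_x=1$. If the local degrees of $x$ for $G$ and $G'$ differ, then $n_x=0$.
\end{lemma}

\begin{proof}
Use a monotone convex interpolation between $G$ and $G'$. By the energy identity, a solution which does not strictly lower the action is constant. If $G=G'$ near $x$, the constant solution at $x$ is regular and contributes $1$. In general, after a small perturbation, all solutions from $x$ to $x$ remain close to $x$. Their Fredholm index is the difference of the two local degrees, so they are not counted if this difference is non-zero.
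\end{proof}

\section{Hamiltonians on a connected sum}\label{secNeck}
\subsection{The neck}
We use the following model for the symplectization of a neighbourhood of the belt sphere:
\[\mathcal N=\big\{(x,y,w)\in[-4,4]\times\R\times\C^{n-1}\;\big|\;(y,w)\neq0\big\},\qquad\lambda=y\,dx+\lambda_{std}.\]
Here $\lambda_{std}$ is the radial Liouville form on $\C^{n-1}$, so that $Z=y\partial_y+\frac12w\partial_w$.

To justify the model, note that $\lambda$ restricts to $\lambda_{std}$ on the sphere $\{x=0,\ y^2+|w|^2=1\}$. The same form appears on the belt sphere of Weinstein's handle. Two contact forms which agree on a hypersurface and define the same orientation can be interpolated linearly near it, so the two germs agree by Gray's argument. Finally, the maps $(x,y)\mapsto(Cx,y/C)$ preserve $\lambda$ and make the $x$-interval as long as we like. Thus we may regard $\mathcal N$ as a subset of $SY$.

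The missing line $\{y=0,\,w=0\}$ plays the role of the core of the handle. The unknown part of $\wW$ sits in its place. Put
\[\rho=\pi|w|^2,\qquad r=\sqrt{y^2+\rho^2}.\]
Both functions are homogeneous. Extend $r$ to a positive homogeneous function on $SY$, and by $0$ to the rest of $\wW$. We identify $Y$ with $\{r=1\}$. The flow of a function $G(x,y,\rho)$ on $\mathcal N$ is given by
\begin{equation}\label{eqFlow}
\dot x=G_y,\qquad\dot y=-G_x,\qquad\dot w=2\pi i\,G_\rho\,w.
\end{equation}

\subsection{Moving the centre off the core}\label{secHam}
We construct two Hamiltonians $H_0\leq H$ in three steps.

\underline{Step 1: A function on $SY$.} Choose a smooth even function $\mu$ with $\mu(0)=1$, $\mu''(0)<0$, $\mu'<0$ on $(0,3)$ and $\mu=0$ on $[3,\infty)$. Define a $Z$-invariant function $m$ on $SY$ by
\[m=2-\mu(x)\Big(2-\frac{y-\rho}{r}\Big)\quad\text{on }\mathcal N,\qquad m=2\quad\text{elsewhere}.\]
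We have $m_x\neq0$ for $0<|x|<3$. On the belt sphere, $m$ has the critical values $1$, $-1$ and $-\sqrt2$, and the value $1$ is attained only at $w=0$, $y>0$. So the only non-negative critical values of $m$ are $1$ and $2$.

Choose a smooth function $\Phi$ with $\Phi=0$ on $[0,\frac12]$, $\Phi''>0$ on $(\frac12,2)$ and $\Phi'=3$ on $[2,\infty)$. Set $f=\Phi(r)-rm$. On the neck, this reads
\begin{equation}\label{eqf}
f=\Phi(r)-2r+\mu(x)(2r-y+\rho).
\end{equation}
For $0<c<3$ put $L(c)=\min_r\big(\Phi(r)-cr\big)$. This function is negative and strictly decreasing. The critical points of $f$ are given by $dm=0$ and $\Phi'(r)=m$. There are two kinds:
\begin{itemize}
\item a compact set of minima with value $L(2)$, which is disjoint from $\{|x|<3\}$;
\item the point $z=(0,y_0,0)$ with $y_0>0$ and $\Phi'(y_0)=1$, which has value $L(1)$.
\end{itemize}
By (\ref{eqf}), $z$ is non-degenerate of index $1$. It is our substitute for the centre of the handle.

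The set $\{f\leq L(c)\}$ projects onto $\{m\geq c\}\subset Y$, with intervals as fibres. The fibrewise minimum of $f$ is a section, so the projection is a homotopy equivalence. Put
\[U_-=\{f\leq L(3/2)\},\qquad U_+=\{f\leq L(1/2)\}.\]
Then $U_-\simeq Y_1^\circ\sqcup Y_2^\circ$. The set $U_+$ is connected and, up to homotopy, arises from $U_-$ by attaching one 1-cell through $z$.

Perturb $f$ near its minima, inside $U_-$ and away from $\{|x|\leq2\}$, so that it becomes Morse. We call the resulting critical points \emph{low}. We arrange that their values differ from $L(2)$ by less than $\Delta/10$, where $\Delta=L(1)-L(2)$.

\underline{Step 2: Extension to $\wW$.} The function $-rm$ has no critical points. Choose a Morse function $g$ on $\wW$ which equals $-rm$ on $\{r\geq1\}$ and, for type (II), equals $const-r_\alpha$ near the negative end. For small $\delta>0$ put
\[f_\delta=\delta\cdot g\circ\varphi_Z^{-\log\delta}\quad\text{on }\{r\leq\tfrac12\},\qquad f_\delta=f\quad\text{on }\{r\geq\delta\}.\]
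On the overlap, both expressions equal $-rm$. The new critical points lie in $\{r\leq\delta\}$, where $f_\delta=O(\delta)$. We call them \emph{high}. For small $\delta$, the sets $U_\pm$ are sublevel sets of $f_\delta$.

There is an $\veps\in(0,\frac1{48})$ with the following properties for all small $\delta$:
\begin{itemize}
\item[(i)] In time $3\veps$, the flow of $f_\delta$ changes $\log r$ by less than $\log2$ while it stays in $\{r\geq\delta\}$. It changes $x$ by less than $1$ while it stays in $\{r\geq\delta,\ |x|\leq2\}$.
\item[(ii)] The function $3\veps f_\delta$ is small in the sense of (F3).
\end{itemize}
Indeed, (i) holds because $X_f$ is $Z$-invariant outside a compact subset of $SY$. By (i), a short closed orbit lies in $\{r\leq\frac12\}$ or in $\{r\geq\frac14\}$. On the first set, the vector field is conjugate to $X_g$, and on the second it is $X_f$. These two fields do not depend on $\delta$ and are $Z$-invariant outside compact sets. So the periods of their non-constant closed orbits have a positive lower bound, and their zeros are non-degenerate for short times. This gives (ii). We fix $\veps$ and set $H_0=\veps f_\delta$.

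\underline{Step 3: Adding a rotation.} Choose smooth cutoff functions with values in $[0,1]$:
\begin{itemize}
\item $\chi$ is even, non-increasing in $|x|$, equal to $1$ near $0$ and supported in $[-1,1]$;
\item $\psi_1$ is equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$;
\item $\psi_2$ is equal to $1$ on $[0,2]$ and vanishes on $[3,\infty)$.
\end{itemize}
Define
\[q(y,\rho)=\rho\,\big(1-\psi_1(y)\,\psi_2(\rho/\delta)\big),\qquad Q=\chi(x)\,q(y,\rho),\qquad H=H_0+\tfrac54Q.\]
For small $\delta$ we have $\supp Q\subset\{|x|\leq1,\ r\geq2\delta\}$, so $Q$ extends by zero to $\wW$. Moreover $q=\rho$ on $\{r\geq\frac12\}$, and $|q_y|\leq3\delta\max|\psi_1'|$. We fix $\delta$ so small that
\begin{equation}\label{eqq}
\tfrac54|q_y|<\veps.
\end{equation}
Near the positive end, $H$ equals $\veps(3-m)r+\frac54\chi\rho$ plus a constant. Thus $H_0$ and $H$ are linear with respect to two different contact forms on $Y$.

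\subsection{The closed orbits and their degrees}
\begin{lemma}\label{lemOrb}
For $\ell=1,2,3$, the Hamiltonian $\ell H$ is admissible, and its 1-periodic orbits are exactly the critical points of $H_0$. We have $H=H_0$ near each of them except $z$, and $H(z)=H_0(z)$. The local degree of $z$ for $\ell H$ is $1-2\ell(n-1)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a 1-periodic orbit of $\ell H$. If $\gamma$ avoids $\supp Q$, it is an orbit of $\ell H_0$, and it is constant by (ii). All low and high critical points arise in this way.

Suppose that $\gamma$ meets $\supp Q$. To leave $\{|x|<2,\ r>\delta\}$, it would have to change $x$ by $1$ or $\log r$ by $\log2$ while following the flow of $\ell H_0$. This is excluded by (i). So $\gamma$ stays in a region where $H$ is a function of $(x,y,\rho)$, and $\rho$ is constant along $\gamma$. We use two sign properties of $H$ in this region.

First, (\ref{eqf}) gives
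\[H_x=\veps\mu'(x)(2r-y+\rho)+\tfrac54\chi'(x)q.\]
Hence $H_x$ vanishes only for $x=0$, and there $H_{xx}<0$.

Second, for $x=0$ we have
\[H_y=\veps\Big(\Phi'(r)\frac yr-1\Big)+\tfrac54q_y.\]
For fixed $\rho$, the function $y\mapsto\Phi'(r)y/r$ is non-decreasing and takes the value $1$ exactly once. This happens at a point $y_\ast(\rho)>0$ with $r>\frac12$. Wherever $q_y\neq0$, we have $\Phi'=0$, and $H_y<0$ by (\ref{eqq}). Therefore $H_y(0,y,\rho)$ has the sign of $y-y_\ast(\rho)$.

At an extremum of $y$ along $\gamma$, the equations (\ref{eqFlow}) give $x=0$ and $\ddot y=-\ell^2H_{xx}H_y$. It follows that $\max y\leq y_\ast\leq\min y$. So $y\equiv y_\ast$ and $x\equiv0$. At such points $q=\rho$, and in unit time $w$ makes
\[\ell H_\rho=\frac{5\ell}4+\ell\veps\Big(1+\Phi'(r)\frac\rho r\Big)\in\Big[\frac{5\ell}4,\ \frac{5\ell}4+12\veps\Big]\subset(\ell,\ell+1)\]
turns. This number is not an integer. Hence $w=0$ and $\gamma\equiv z$.

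The linearized flow at $z$ is hyperbolic in the $(x,y)$-plane and rotates each of the $n-1$ complex coordinates by between $\ell$ and $\ell+1$ turns. So $z$ is non-degenerate. For $\ell H_0$ its local degree is $1$, and every additional full turn in a complex coordinate lowers the degree by $2$.
\end{proof}

\subsection{Connected sums and Floer cohomology}
\begin{proof}[\textnormal{\textbf{Proof of Proposition \ref{propA}}}]
Put $F_\ell=FH(\ell H)$, with the products from (F2). Let $\iota$ be induced by the continuation map
\[\iota_\sharp:FC(\ell H_0)\longrightarrow FC(\ell H),\]
whose source computes $H^\ast(\wW)$ by (F3).

In both complexes, the high points span a subcomplex, and so do the high points together with $z$. The map $\iota_\sharp$ preserves this filtration. By Lem.~\ref{lemTri} and Lem.~\ref{lemOrb}, it is an isomorphism on the high subcomplex, zero on the subquotient $\K z$, and an isomorphism on the low quotient. The low quotient of $FC(\ell H_0)$ computes $H^\ast(U_-)$. Projection to the low quotient therefore defines
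\[\res:F_\ell\longrightarrow H^\ast(U_-)=H^\ast(Y_1^\circ)\times H^\ast(Y_2^\circ),\]
and $\res\circ\,\iota$ is the usual restriction.

We check that products descend to the low quotients. Let $\ell+\ell'\leq3$, and suppose that one input is not low, so that its $f_\delta$-value is at least $L(2)+\Delta$. By (F2), the $f_\delta$-value of the output is at least the weighted mean of those of the inputs, up to a small error. It thus exceeds $L(2)+\Delta/3-\Delta/10$, and the output is not low.

The same estimate applies to the homotopy comparing the products for $H_0$ and $H$. Hence the two products on the low quotients agree in cohomology, and they equal the cup product by (F3). This proves (1).

Let $D_\ell$ be the cohomology of the cone of $\iota_\sharp$. The filtration identifies it with the cohomology of the cone of the zero map $\K z\to\K z$. The copy of $z$ in the source has degree $1$ and contributes a generator of degree $0$. The copy in the target contributes one of odd degree $1-2\ell(n-1)$. This gives the triangle in (2) and the degrees in (3).

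To compute $p$, divide the source of $\iota_\sharp$ by its high subcomplex and project the target to its low quotient. The resulting map of complexes computes the restriction $H^\ast(U_+)\to H^\ast(U_-)$. On cones, this operation kills the odd generator of $D_\ell$ and identifies the even one with a generator of $H^1(U_+,U_-)$. So on even classes, $p$ is the composition of $\res$ with the connecting map
\[H^\ast(U_-)\longrightarrow H^{\ast+1}(U_+,U_-)=\K.\]
The 1-cell through $z$ joins the two components of $U_-$. For a suitable orientation of this cell, we obtain $p=k_2-k_1$. This completes (2).

With local coefficients, each generator is replaced by the fibre of $\mathcal L$ over it, and constant solutions act as the identity. The constructions of $\iota$, $\res$ and the triangle are unchanged, which proves (4).
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Proposition \ref{propB}}}]
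For type (I), let $\sigma$ be the map to the direct limit in (F4).

For type (II), take a function of $r_\alpha$ which is affine near both ends and has a single critical level, consisting of minima. Perturb it to a Morse function in a thin neighbourhood of this level. Scale the result down to a function $G_0$ such that $3G_0$ is small and the homogeneous part of $G_0$ is less than that of $H_0$.

Now add to $G_0$ a convex non-decreasing function of $r_\alpha$ which is supported near the positive end and is affine at infinity. We obtain a function $G\geq G_0$. Choose the final slope so large that the homogeneous part of $G$ exceeds that of $H$, and so that no $\ell G$ has 1-periodic orbits at infinity.

The region where $G\neq G_0$ is invariant, and there $X_G$ is a non-zero multiple of $R_\alpha$. It contains no contractible closed orbit, by the choice of $\alpha$. So Lem.~\ref{lemTri} shows that the composition of continuation maps
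\[FH(\ell G_0)\longrightarrow FH(\ell H_0)\overset{\iota}{\longrightarrow}FH(\ell H)\overset{\sigma}{\longrightarrow}FH(\ell G)=:S_\ell\]
is an isomorphism. The first map is an isomorphism by (F3), and hence so is $\sigma\circ\iota$. This argument works for all local coefficients. Finally, $\sigma$ respects products by (F2).
\end{proof}

\end{document}
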